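\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lag}{Lag}
\DeclareMathOperator{\Flag}{Flag}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{xmpl}[thm]{Example}
\newtheorem*{conj}{Conjecture}

\title[Fibrations of domains of discontinuity]{Fibrations of domains of discontinuity for positive representations via pinching}
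\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}
Let $S$ be a closed oriented surface of genus $g\geq2$ and let $\Gamma=\pi_1(S)$. A Fuchsian representation $\phi:\Gamma\to\SL(2,\R)$ is the holonomy of a geometric structure on $S$: it acts properly on the two discs of $\mathbb{CP}^1\setminus\mathbb{RP}^1$, and each quotient is a copy of $S$. For a simple Lie group $G$ of higher rank, the role of Fuchsian representations is played by the higher Teichm\"uller spaces, the components of $\Hom(\Gamma,G)$ which contain only discrete and faithful representations. The known ones consist of $\Theta$--positive representations \cite{GW,GLW,BGLPW}, among which are the Hitchin representations, or of maximal representations \cite{BIW}. No others are expected.

All these representations are Anosov. For a $\theta$--Anosov representation $\rho$, the work of Guichard and Wienhard \cite{GW12} and of Kapovich, Leeb and Porti \cite{KLP18} attaches to each balanced ideal $I$ an open subset $\Omega^I_\rho$ of a flag variety $\F$, with compact quotient
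\[\W_\rho^I=\rho(\Gamma)\backslash\Omega_\rho^I.\]
The construction does not say what this manifold has to do with $S$. The expected answer is recorded in \cite[Conjecture 13]{Wie} and the sentence following it.

\begin{conj}[Guichard--Wienhard]
If $\rho$ lies in a higher Teichm\"uller space, then every $\W^I_\rho$ is a fiber bundle over $S$. In particular, $\rho$ is the holonomy of a $(G,\F)$--structure on a compact fiber bundle over $S$.
\end{conj}

Alessandrini, Maloni, Tholozan and Wienhard \cite{AMTW} proved this when $\rho$ can be deformed to a representation which factors through a compact extension of $\SL(2,\R)$. Their fibration comes from the action of $\SL(2,\R)$ on the domain. It is not available in the exceptional components for $\Sp(4,\R)$ and $\SO(p,p+1)$ \cite{Got,Col}, which contain no such representation and whose number grows with the genus.

Our main result proves the conjecture for all $\Theta$--positive and all maximal representations, and identifies the fiber and the structure group. Let $\iota:\SL(2,\R)\to G$ be the $\Theta$--principal homomorphism (the diagonal one, in the maximal case) and let $C$ be its centralizer, which is compact. Let $M^I$ be the fiber of \cite{AMTW} for $\iota\circ\phi$. It is a closed manifold with an action of $\SO(2)\times C$. Finally let $\mathcal P_\phi=\phi(\Gamma)\backslash\SL(2,\R)$, a principal $\SO(2)$--bundle over $S$.

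\begin{thma}
Let $G$ be a connected linear simple Lie group and let $\rho:\Gamma\to G$ be $\Theta$--positive or maximal. There is a principal $C$--bundle $\mathcal P$ over $S$ such that, for every flag variety $\F$ of $G$ or of $G_\C$ and every balanced ideal $I$ of the corresponding Anosov type, there is a diffeomorphism
\[\W_\rho^I\cong(\mathcal P_\phi\times_S\mathcal P)\underset{\SO(2)\times C}{\times}M^I.\]
The resulting smooth fibration $\W^I_\rho\to S$ lifts to a $\Gamma$--equivariant fibration $\Omega_\rho^I\to\tilde S$.
\end{thma}

Thus all components have the same fiber, and a single bundle $\mathcal P$ accounts for all the quotient manifolds of a given component. For example, for maximal representations into $\Sp(4,\R)$, the homomorphism $\iota$ is the sum of two standard representations, and Hart \cite{Hart} showed that its fiber in $\mathbb{CP}^3$ is $S^2\times S^2$. So every maximal representation into $\Sp(4,\R)$, exceptional or not, is the holonomy of a complex projective structure on an $(S^2\times S^2)$--bundle over $S$. Since $\W^I_\rho$ does not change under Anosov deformations, Theorem A also applies to the Anosov deformations of $\rho$ in $G_\C$.

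Without positivity the quotient need not fiber, as the wildly knotted limit circles in $S^3$ of Gromov, Lawson and Thurston show (see \cite[Section 1]{AMTW}). Our second result says that, in high dimensions, such a failure requires a domain which is not simply-connected.

\begin{thmb}
Let $\rho$ be any Anosov representation of $\Gamma$ into a semisimple Lie group, and let $\Omega^I_\rho\subset\F$ be the domain of a balanced ideal, with $\dim_\R\F\geq7$. If $\Omega_\rho^I$ is connected and simply-connected, then $\W^I_\rho$ is a smooth fiber bundle over $S$.
\end{thmb}

The hypothesis can be checked in the three families of domains of \cite{GW12} whose members for $n=2$ are the subject of \cite{Hart}.

\begin{corc}
Let $n\geq3$. The manifold $\W^I_\rho$ is a smooth fiber bundle over $S$ for
\begin{enumerate}[label=\normalfont(\roman*)]
\item every $\{1,n\}$--Anosov $\rho:\Gamma\to\SL(n+1,\R)$, with $\F=\Flag_{1,n}(\C^{n+1})$;
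\item every $\{n\}$--Anosov $\rho:\Gamma\to\SL(2n,\R)$, with $\F=\mathbb{CP}^{2n-1}$;
\item every $\{1\}$--Anosov $\rho:\Gamma\to\Sp(2n,\R)$, with $\F=\Lag(\C^{2n})$.
\end{enumerate}
\end{corc}

Besides \cite{AMTW,Hart}, fibrations for deformations of Fuchsian representations were obtained by Dumas and Sanders \cite{DS}, Alessandrini, Davalo and Li \cite{ADL}, and Davalo \cite{Dav}. In exceptional components, the only earlier case we know is the domain in $\mathbb{RP}^3$ for $\Sp(4,\R)$, or equivalently in the space of photons for $\SO_0(2,3)$. It was announced by Guichard and Wienhard and treated with maximal surfaces by Collier, Tholozan and Toulisse \cite{CTT}. We do not compute $M^I$ in new cases, and we do not compare $\mathcal P$ with the invariants coming from Higgs bundles.

The proof of Theorem A works in all dimensions and does not use the classification of components. We cut $S$ along a simple closed curve. On the remaining surface the group is free, and every positive representation can be deformed into $\iota(\SL(2,\R))\,C$. The difficulty is to cut $\W^I_\rho$ accordingly. Positivity provides a flow whose cross-section, called a wall, is canonical up to isotopy, but a wall is in general not embedded in $\W^I_\rho$. We show that the curve can be pinched inside any positive component, and that this makes the wall embedded. We then deform the cut-open manifold and follow the gluing map, which produces $\mathcal P$. The idea of describing exceptional components by Fuchsian pieces goes back to the hybrid representations of \cite{GW10}.

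Theorem B is an application of classical high-dimensional topology. See \cite{FLS} for related results on approximate fibrations and block bundles.

\medskip\noindent\textbf{Outline of the paper.} Section \ref{sec:lie} collects the facts on positivity that we need, and Section \ref{sec:anosov} those on domains of discontinuity. Walls are constructed in Section \ref{sec:walls}. In Section \ref{sec:pinch} we pinch a curve and obtain an embedded wall (Proposition \ref{collar}). Theorem A is proved in Section \ref{sec:top} (Theorem \ref{main}). Theorem B and Corollary C are proved in Section \ref{sec:sc}, which does not use positivity.

\section{Lie theory and positivity}\label{sec:lie}
To include maximal representations of non-tube type, we allow compact factors. In Sections \ref{sec:lie}--\ref{sec:top}, $G$ is the identity component of the real points of a connected reductive algebraic group $\mathbf G$. We assume that $G$ has compact center and a single non-compact simple factor, which carries a $\Theta$--positive structure.

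Let $LU$ and $LU^-$ be the standard opposite parabolic subgroups of type $\Theta$. They fix transverse points $\infty$ and $0$ of the flag variety $\F_\Theta$. We identify $U$ with the set of flags transverse to $\infty$ through $u\mapsto u\cdot0$, so that $L$ acts on it by conjugation. The Lie algebra is graded, $\g=\bigoplus\g_j$, with $\g_0=\mathfrak l$, and $\mathfrak u$ is generated by $\g_1=\bigoplus_{\alpha\in\Theta}\mathfrak u_\alpha$, a sum of irreducible $L$--modules. Let $\pi:U\to\g_1$ be the abelianization.

A sequence $g_n$ is \emph{contracting}, with attracting pole $y^+$ and repelling pole $y^-$, if $g_n^{\pm1}\to y^\pm$ locally uniformly on the dense open set of flags transverse to $y^\mp$. We will use the following criterion \cite[Section 4]{KLP17}.
\begin{itemize}
\item[(C)] If $g_n$ converges to a point $y$ uniformly on a non-empty open set, then a subsequence is contracting with attracting pole $y$.
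\end{itemize}

\subsection{Positive structures}
The positive structure consists of closed acute convex cones $c_\alpha\subset\mathfrak u_\alpha$ invariant under the identity component $L^\circ$. Each is unique up to sign. Let $c=\bigoplus c_\alpha$, with interior $\mathring c$, and let $L^*\supset L^\circ$ be its stabilizer in $L$. Let $U^{\geq0}$ be the semigroup generated by the sets $\exp c_\alpha$ and let $U^{>0}$ be its interior. The following facts are from \cite{GW}.
\begin{itemize}
\item[(P1)] $U^{>0}$ is a connected component of the set of flags transverse to $0$ and $\infty$. Its closure in $U$ is $U^{\geq0}$, and $U^{\geq0}U^{>0}U^{\geq0}= U^{>0}$. Every element of $U^{\geq0}$ is a product of a bounded number of elements of $\bigcup\exp c_\alpha$. Hence $\pi:U^{\geq0}\to c$ is proper and vanishes only at the identity. Moreover $\exp\mathring c\subset U^{>0}$ and $\pi(U^{>0})=\mathring c$.
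\item[(P2)] The spaces $\mathfrak u_{\pm\alpha}$ generate a Hermitian Lie algebra of tube type whose symmetric cone is $\mathring c_\alpha$. At most one $\mathfrak u_\alpha$ has dimension greater than one. The group $L^\circ$ acts properly and transitively on $\mathring c$.
\item[(P3)] There is an $\mathfrak{sl}_2$--triple $(e_+,h,e_-)$ with $e_+\in\mathring c$ and $\ad h=2j$ on $\g_j$. It defines the $\Theta$--principal homomorphism $\iota:\SL(2,\R)\to G$.
\end{itemize}
The centralizer $C$ of $\iota$ is the stabilizer of $e_+$ in $L$. So $C$ is compact and $L^*/C\cong\mathring c$ is contractible. The $\iota$--equivariant circle $\xi_\iota:\mathbb{RP}^1\to\F_\Theta$, $t\mapsto\exp(te_+)\cdot0$, is fixed pointwise by $C$.

\begin{lem}\label{face}
If $\mathfrak f$ is the linear span of a face of $c$, then $[[\g_{-1},\mathfrak f],\mathfrak f]\subset\mathfrak f$.
\end{lem}
\begin{proof}
We have $\mathfrak f=\bigoplus\mathfrak f_\alpha$, where $\mathfrak f_\alpha$ is spanned by a face of $c_\alpha$, and $[\g_{-1},\mathfrak f]=\sum[\mathfrak u_{-\alpha},\mathfrak f_\alpha]$. We must show that each summand preserves each $\mathfrak f_\beta$, and we may assume $\dim\mathfrak u_\beta>1$. For $\alpha\neq\beta$, the line $[\mathfrak u_{-\alpha},\mathfrak u_\alpha]$ is central in $\mathfrak l$ and acts on $\mathfrak u_\beta$ by scalars. For $\alpha=\beta$, the double bracket is a multiple of the triple product of the Euclidean Jordan algebra $\mathfrak u_\beta$, and $\mathfrak f_\beta$ is the Peirce $1$--space of an idempotent. The Peirce rules give $\{\mathfrak f_\beta,\mathfrak u_\beta,\mathfrak f_\beta\}\subset\mathfrak f_\beta$; see \cite[Chapter IV]{FK}.
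\end{proof}

\subsection{Positive tuples and diamonds}
For $u,u'\in U$ write $u<u'$ if $u^{-1}u'\in U^{>0}$, and $u\leq u'$ if $u^{-1}u'\in U^{\geq0}$. By (P1), closed order intervals are compact, they shrink to a point when both ends converge to that point, and bounded monotone sequences converge. Set
\[D^+=\{u>0\},\qquad D^-=\{u<0\}.\]
The element $w=\iota\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ exchanges $0$ with $\infty$ and $D^+$ with $D^-$.

A tuple is \emph{positive} if it is a $G$--translate of some $(u_1,\dots,u_{n-1},\infty)$ with $u_1<\dots<u_{n-1}$. By (P1), the positive tuples form a connected component of the space of pairwise transverse tuples. This component contains the images under $\xi_\iota$ of cyclically ordered tuples, so it is invariant under cyclic permutations. An $L$--translate of $U^{>0}$ is equal to $U^{>0}$ or disjoint from it, and therefore:
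\begin{itemize}
\item[($*$)] If $u_i<u_j$ for some $i<j$, then $(u_1,\dots,u_{n-1},\infty)$ is positive if and only if $u_1<\dots<u_{n-1}$.
\end{itemize}

Let $E\subset\mathbb{RP}^1$ have at least three points. A map $\xi:E\to\F_\Theta$ is \emph{positive} if it sends cyclically ordered tuples to positive tuples. Let $J$ be the open arc running positively from $t_1\in E$ to $t_2\in E$. A \emph{frame} of $J$ is an element $\beta\in G$ such that $\beta^{-1}\xi$ sends $t_1$ to $0$, sends $t_2$ to $\infty$, and is increasing on $E\setminus\{t_2\}$. The frames of $J$ form a coset of $L^*$, and $\beta D^+$ is the \emph{diamond} of $J$. The diamond of the complementary arc is $\beta D^-$. It follows from ($*$) that nested arcs have nested diamonds. Hence a flag in the diamond of $J$ is transverse to $\xi(E\setminus J)$ and to the diamond of any arc disjoint from $J$.

\subsection{The positive semigroup}
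Define
\[\Sigma=\{g\in G:\ 0<g0<g\infty\ \text{ and }\ g^{-1}\infty<g^{-1}0<0\},\qquad\mathcal C=\mathring c-\Ad(w)\mathring c .\]
The set $\mathcal C\subset\g_1\oplus\g_{-1}$ is an $L^*$--invariant convex cone containing $e_++e_-$. If $g\in\Sigma$ and $0<y<y'$, then $(g^{-1}\infty,g^{-1}0,0,y,y',\infty)$ is positive, so ($*$) gives
\[0<g0<gy<gy'<g\infty.\]
A symmetric statement holds for $g^{-1}$ on $D^-$. Thus $\Sigma$ is a semigroup with $L^*\Sigma L^*=\Sigma$, and $g^{\pm1}\overline{D^\pm}\subset D^\pm$ for $g\in\Sigma$. If $\beta,\beta'$ are frames of arcs $J,J'$ with $\overline{J'}\subset J$, then $\beta^{-1}\beta'\in\Sigma$.

\begin{lem}\label{semigroup}\leavevmode
\begin{enumerate}[label=\normalfont(\roman*)]
\item If $Z:[0,\infty)\to\mathcal C$ is continuous, $\dot g=Z(t)g$ and $g(0)=1$, then $g(t)\in\Sigma$ for all $t>0$.
\item If $\Sigma_0\subset\Sigma$ is compact, the diameter of $g_1\cdots g_nD^+$ tends to $0$ as $n\to\infty$, uniformly in $g_i\in\Sigma_0$.
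\end{enumerate}
\end{lem}
\begin{proof}
(i) It suffices to treat small $t$, since the argument is locally uniform in the starting time. Write $Z=Z^++Z^-$ with $Z^\pm\in\g_{\pm1}$, and $g=g(t)=ulu^-\in UL^\circ U^-$. Let $d_t=\exp(\frac12(\log t)h)$, which acts on $\g_j$ by $t^j$. The path $s\mapsto d_t^{-1}g(st)d_t$ is generated by $Z^+(st)+t^2Z^-(st)$. Hence $d_t^{-1}ud_t\to\exp Z^+(0)$ as $t\to0$, and in the same way $d_tu^-d_t^{-1}\to\exp Z^-(0)$. So for small $t$ we have $u\in U^{>0}$ and $(u^-)^{\pm1}\infty\in D^\pm$. This gives $0<g0<g\infty$ and $g^{-1}\infty<0$. Then $(g^{-1}\infty,g^{-1}0,0,\infty)$ is positive, and ($*$) gives $g\in\Sigma$.

(ii) By Dini's theorem on $\Sigma_0^{\mathbb N}$, it suffices to treat one infinite sequence. Let $p_n=g_1\cdots g_n$. The flags $p_n0$ increase and the flags $p_n\infty$ decrease, so they have limits $y\leq y'$. Pass to a subsequence along which $g_{n+1}$ converges. The intervals $(0,g_{n+1}0)$ then contain a fixed open set, which $p_n$ maps into $(p_n0,p_{n+1}0)$. So $p_n\to y$ on an open set. Likewise $p_n\to y'$ on another open set, and (C) forces $y=y'$. Since $p_nD^+\subset(p_n0,p_n\infty)$, we are done.
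\end{proof}

\section{Anosov representations and domains of discontinuity}\label{sec:anosov}
A representation $\rho$ of a hyperbolic group is \emph{Anosov} if it has a continuous equivariant limit map $\xi$ which sends distinct boundary points to transverse flags, and $\rho(\gamma_n)$ is contracting with poles $\xi(t^\pm)$ whenever $\gamma_n^{\pm1}\to t^\pm$ (see \cite[Section 2]{AMTW}).

Identify $\tilde S=\HH^2$ and $\partial\Gamma=\mathbb{RP}^1$ through $\phi$. A representation $\rho:\Gamma\to G$ is \emph{$\Theta$--positive}, or just positive, if it has an equivariant positive map $\partial\Gamma\to\F_\Theta$ for some choice of signs of the cones. Positive representations are Anosov, with positive limit map \cite{GLW}, and they form a union of connected components of $\Hom(\Gamma,G)$ \cite{BGLPW}. Limit maps vary continuously, so one choice of signs serves for a whole component. We always use this choice, also in the definition of $\iota$.

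\subsection{Thickenings}
Let $G'\supset G$ be a connected linear semisimple group with a self-opposite flag variety $\F'_\theta$. We call it a \emph{compatible extension} if there is a $G$--equivariant map $j:\F_\Theta\to\F'_\theta$ which preserves transversality, such that every contracting sequence of $G$ with poles $y^\pm$ is contracting on $\F'_\theta$ with poles $j(y^\pm)$. Anosov representations into $G$ are then $\theta$--Anosov in $G'$.

\begin{xmpl}\label{ext}
If $G$ is simple, then $G$ and $G_\C$ are compatible extensions. Next, let $G'$ be simple Hermitian and not of tube type. A maximal representation into $G'$ preserves a maximal subdomain of tube type and has a positive map to its Shilov boundary \cite{BIW}. The stabilizer $G$ of this subdomain is connected, and locally isomorphic to $\mathrm S(\mathrm U(p,p)\times\mathrm U(q-p))$, $\SO^*(4n)\times\SO(2)$ or $\SO(2,8)\times\SO(2)$. It has the same Cartan subspace as $G'$, and the inclusion of Shilov boundaries makes $G'$ and $G'_\C$ compatible extensions.
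\end{xmpl}

Fix a compatible extension, a flag variety $\F$ of $G'$, and a balanced ideal $I$ of relative positions between $\F'_\theta$ and $\F$. This is a lower set for the Bruhat order which the longest element of the Weyl group exchanges with its complement. For $x\in\F_\Theta$, let $\Phi_x\subset\F$ be the compact set of flags whose position relative to $j(x)$ lies in $I$. Write $\Phi(E)=\bigcup_{x\in E}\Phi_x$. We drop $I$ from the notation. The following facts are from \cite{KLP18}; for the statement on families see \cite[Theorem 9.12]{GW12}, \cite[Section 7]{KLP14} and \cite[Section 5]{DS}.
\begin{itemize}
\item[(T1)] If $x$ and $y$ are transverse, then $\Phi_x\cap\Phi_y=\varnothing$.
\item[(T2)] If $g_n$ is contracting with poles $y^\pm$, $\omega_n\to\omega$ and $g_n\omega_n\to\omega'$, then $\omega\in\Phi_{y^-}$ or $\omega'\in\Phi_{y^+}$.
\item[(T3)] An Anosov representation $\rho$ of a torsion-free group acts freely, properly and cocompactly on $\Omega_\rho=\F\setminus\Phi(\operatorname{im}\xi)$. Along a smooth path of Anosov representations, the quotients $\W_\rho$ form a smooth fiber bundle over the interval.
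\end{itemize}

\subsection{The Fuchsian model}
Let $\Omega_\iota=\F\setminus\Phi(\xi_\iota(\mathbb{RP}^1))$. By \cite[Theorem 3.1]{AMTW}, there is a smooth $\SL(2,\R)$--equivariant map $p:\Omega_\iota\to\HH^2$. Replacing $p(\omega)$ by the barycenter of $p(C\omega)$ for the Haar measure of $C$, we make $p$ invariant under $C$. By equivariance $p$ is a fibration, and by (T3) its fiber $M=p^{-1}(i)$ is compact. Thus
\begin{equation}\label{model}
\Omega_\iota=(\SL(2,\R)\times C)\underset{\SO(2)\times C}{\times}M .
\end{equation}
Extend $p$ to $\bar p:\F\to\overline{\HH^2}$ by sending $\Phi_{\xi_\iota(t)}$ to $t$. This map is continuous. Indeed, suppose that $\iota(g_n)m_n\to\omega$ with $m_n\in M$, and that $g_n\cdot i\to t\in\mathbb{RP}^1$. Then (T2) gives $\omega\in\Phi_{\xi_\iota(t)}$.

\section{Walls}\label{sec:walls}
We now construct the hypersurface which will lie over a closed curve. Let $\Omega_*=\F\setminus(\Phi_0\cup\Phi_\infty)$. Let $\mathcal L\subset L^*$ be the open set of elements all of whose eigenvalues on $\mathfrak u$ have modulus greater than $1$. We consider a group $R$ acting on $\mathcal O=Q\times\Omega_*$ in one of two ways.
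\begin{enumerate}[label=(\Alph*)]
\item $Q$ is a point, an interval or a square, $A:Q\to\mathcal L$ is smooth, and $R=\Z$ is generated by $(q,\omega)\mapsto(q,A(q)\omega)$.
\item $Q$ is a point and $R=\overline{\langle k\rangle}\exp(\R X)$, where $k\in L^*$ is elliptic and commutes with $X\in\mathfrak l$, and $\exp X\in\mathcal L$.
\end{enumerate}
In both cases $\lambda\in R$ acts over $q$ by an element $\lambda_q\in L^*$. Large powers of elements of a compact subset of $\mathcal L$ are contracting with poles $0$ and $\infty$. By (T2), the action on $\mathcal O$ is proper, and every orbit travels from $\Phi_0$ to $\Phi_\infty$. So every orbit has a point outside fixed small neighborhoods of these two sets, and $\mathcal O/R$ is compact.

A \emph{positive field} is a smooth map $Z:\mathcal O\to\mathcal C$ with $Z(q,\lambda_q\omega)=\Ad(\lambda_q)Z(q,\omega)$. Let $\vartheta\geq0$ be a smooth compactly supported function on $\Omega_*$ which does not vanish identically on any orbit. Since $\mathcal C$ is a convex cone, every smooth $Z':\mathcal O\to\mathcal C$ gives a positive field
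\begin{equation}\label{average}
Z(q,\omega)=\int_R\vartheta(\lambda_q^{-1}\omega)\,\Ad(\lambda_q)Z'(q,\lambda_q^{-1}\omega)\,d\lambda .
\end{equation}
Through the action of $\g$ on $\F$, a positive field defines an $R$--invariant vector field tangent to the fibers of $\mathcal O\to Q$. Let $\psi^t$ be its flow, which is complete.

\begin{defn}
A \emph{wall} for $Z$ is a decomposition $\mathcal O=V^+\cup V^-$ into closed $R$--invariant sets such that
\begin{enumerate}[label=(\roman*)]
\item $Y=V^+\cap V^-$ is a smooth hypersurface which the flow crosses transversally from $V^-$ to $V^+$;
\item the \emph{cores} $K^\pm=\bigcap_t\psi^t(V^\pm)$ lie in $Q\times\Phi(D^\pm)$.
\end{enumerate}
\end{defn}

The next proof is Conley's construction of a cross-section between an attractor and a repeller \cite{Con}.

\begin{prop}\label{wall}
Let $Z$ be a positive field and let $x^\pm\in D^\pm$. There is a wall with $Q\times\Phi_{x^\pm}\subset\Int V^\pm$. All walls for $Z$ have the same cores.
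\end{prop}
\begin{proof}
By Lemma \ref{semigroup}(i), for $o=(q,\omega)$ and $t>0$ we have $\psi^t(o)=(q,g_t(o)\omega)$, where $g_t(o)\in\Sigma$ is a cocycle. Choose a compact set $F$ with $RF=\mathcal O$. By properness,
\[\Sigma_0=\{\lambda_qg_t(o):\ o=(q,\omega)\in F,\ t\in[1,2],\ \lambda\psi^t(o)\in F\}\]
is a compact subset of $\Sigma$. If $o\in F$, $t\geq1$ and $\lambda\psi^t(o)\in F$, then $\lambda_qg_t(o)$ is a product of $\lfloor t\rfloor$ elements of $\Sigma_0$.

Let $D_0^\pm=\Sigma_0^{\pm1}\overline{D^\pm}\cup\{x^\pm\}$, a compact subset of $D^\pm$. For $t\geq1$, the map $\psi^{\pm t}$ sends $Q\times\Phi(D^\pm)$ into $R\cdot(Q\times\Phi(D_0^\pm))$. Hence
\[T^\pm=R\cdot\bigcup_{0\leq t\leq1}\psi^{\pm t}\big(Q\times\Phi(D_0^\pm)\big)\]
is closed, is contained in $Q\times\Phi(D^\pm)$, and is mapped into itself by $\psi^{\pm t}$ for $t\geq0$. By (T1), $T^+$ and $T^-$ are disjoint.

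We claim that, for any $R$--invariant open neighborhoods $N^\pm$ of $T^\pm$, there is $t_0>0$ with
\begin{equation}\label{northsouth}
\psi^t(\mathcal O\setminus N^-)\subset N^+\qquad\text{for }t\geq t_0 .
\end{equation}
Otherwise, longer and longer products of elements of $\Sigma_0$ would carry points of $F\setminus N^-$ to points of $F\setminus N^+$. By Lemma \ref{semigroup}(ii) and (C), a subsequence of these products is contracting, with poles in $D_0^-$ and $D_0^+$. This contradicts (T2).

Choose a smooth $R$--invariant function $f_0:\mathcal O\to[-1,1]$ equal to $\pm1$ on such neighborhoods $N^\pm$, and set
\[f=\int_{-2t_0}^{2t_0}f_0\circ\psi^t\,dt,\qquad V^\pm=\{\pm f\geq0\}.\]
By \eqref{northsouth}, $f(o)>0$ if $\psi^{-2t_0}(o)\notin N^-$, and $f(o)<0$ if $\psi^{2t_0}(o)\notin N^+$. So wherever $f=0$, its derivative along the flow is $2$. Also $\pm f>0$ on $T^\pm$. Applying \eqref{northsouth} with $N^-=\Int V^-$ and $N^+$ arbitrary gives $K^+\subset T^+$, and similarly $K^-\subset T^-$. So $V^\pm$ is a wall as required.

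Finally, let $V_1^\pm$ and $V_2^\pm$ be two walls. If a flow line in $K_1^+$ met $V_2^-$, it would stay in $V^-_2$ in the past, and its backward limit set in $\mathcal O/R$ would lie in $(K_1^+\cap K_2^-)/R$. This set is empty by (T1). So $K_1^+\subset K_2^+$, and the other inclusions follow by symmetry.
\end{proof}

Every flow line outside the cores crosses every wall exactly once. In case (A) it follows that
\[\mathcal Y=\big(\mathcal O\setminus(K^+\cup K^-)\big)/(\Z\times\R)\]
is a smooth fiber bundle over $Q$ with closed fibers, canonically identified with $Y/\Z$ for every wall. Also, as $t\to\infty$, the sets $\psi^{\pm t}(V^\pm)/\Z$ form a basis of neighborhoods of $K^\pm/\Z$.

\begin{xmpl}\label{modelwall}
Let $\ell\subset\HH^2$ be the imaginary axis, bounding the closed half-planes $H^\pm=\{\pm\operatorname{Re}z\geq0\}$, with open arcs at infinity $J^\pm$. Suppose that $A(Q)\subset\exp(\R h)C$ and that $Z=\mu_+e_++\mu_-e_-$ for positive functions $\mu_\pm$. Along a flow line in $\Omega_\iota$, the point $z=p(\omega)$ satisfies $\dot z=\mu_+-\mu_-z^2$, so $\arg z$ strictly decreases. Hence $V^\pm=Q\times\bar p^{-1}(H^\pm\cup J^\pm)$ satisfies (i). The continuous invariant function $\arg\bar p$ attains its maximum on $K^+$, and this maximum must be $0$. The same argument applies to $K^-$. So $V^\pm$ is a wall, with $Y=Q\times p^{-1}(\ell)$.
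\end{xmpl}

\section{Pinching a simple closed curve}\label{sec:pinch}
Fix standard generators $a,b,a_2,b_2,\dots,a_g,b_g$ of $\Gamma$, and let
\[\Gamma_1=\langle a,\,bab^{-1},\,a_2,b_2,\dots,a_g,b_g\rangle.\]
This is the fundamental group of the surface $S_1$ obtained by cutting $S$ along the geodesic of $a$. We choose conventions so that $a$ has axis $\ell$ and attracting point $\infty$, and so that the lift $\tilde S_1$ preserved by $\Gamma_1$ lies in $H^-$. The half-planes complementary to $\tilde S_1$ are then the $\Gamma_1$--translates of $H^+$ and $bH^-$. Below, a \emph{half-plane} means a $\Gamma$--translate of $H^+$ or $H^-$.

A positive representation $\rho$ is \emph{normalized} if $1\in G$ is a frame of $J^+$. This can be arranged by conjugation, continuously along paths, and it implies $\rho(a)\in\mathcal L$. The goal of this section is the following statement.

\begin{prop}\label{collar}
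Every normalized positive representation can be deformed, through such representations, to a representation $\rho$ with limit map $\xi$ for which the following holds. There are a positive field $Z_0$ and a wall $V^\pm\subset\Omega_*$ for $\langle\rho(a)\rangle$ such that, writing $V(\gamma H^\pm)=\rho(\gamma)V^\pm$,
\begin{enumerate}[label=\normalfont(\roman*)]
\item $\Phi(\xi(J^\pm))\subset\Int V^\pm$;
\item $V(H)\cap V(H')=\varnothing$ whenever $H$ and $H'$ are disjoint half-planes.
\end{enumerate}
\end{prop}

\subsection{Shortening the curve}
For a hyperbolic element $X\in\g$, let $N_X^\pm$ be the unipotent subgroups corresponding to the positive and the negative eigenvalues of $\ad X$.

\begin{lem}\label{generic}
After a small deformation, $\rho(a)=k\exp X$, with $k$ elliptic, $X$ hyperbolic and $\Ad(k)X=X$, and $\rho(b)\in N_X^-Z_G(X)N_X^+$.
\end{lem}
\begin{proof}
The centralizer of $\rho(\Gamma)$ fixes the limit curve pointwise. So it lies in $L^*$ and fixes a point of $\mathring c$, and it is compact. Let $\mathfrak t$ be a maximal abelian subalgebra of its Lie algebra and let $\mathbf H=Z_{\mathbf G}(\mathfrak t)$, a connected reductive group containing $\rho(\Gamma)$. The $\rho$--invariant vectors of $\mathfrak h$ lie in $\mathfrak t$, which is central in $\mathfrak h$. Therefore the projection $\bar\rho$ of $\rho$ to the adjoint group $\bar{\mathbf H}$ is a smooth point of $\Hom(\Gamma,\bar{\mathbf H})$ \cite{Gol}. Its small real deformations lift to deformations of $\rho$ in $\mathbf H\cap G$, and they are Zariski dense in the irreducible component through $\bar\rho$.

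By Li's theorem \cite{Li}, $\Hom(\Gamma,\bar{\mathbf H})$ has exactly $|\pi_1(\bar{\mathbf H})|$ irreducible components. Every element of a connected complex semisimple group is a commutator \cite{Ree}. So the irreducible components are the level sets of the obstruction to lifting to the universal cover, and each maps onto $\bar{\mathbf H}^2$ under evaluation at $(a,b)$. We may thus assume that $(\rho(a),\rho(b))$ is generic, in the sense that $\rho(a)$ is regular semisimple in $\mathbf H$ and that $\rho(b)\in\mathbf B^-\mathbf B^+$ for each of the finitely many pairs of opposite Borel subgroups of $\mathbf H$ containing $\rho(a)$.

Let $\rho(a)=k\exp X$ be the Jordan decomposition, and take a pair for which the eigenvalues of $\pm\ad X$ on the Lie algebra of $\mathbf B^\pm$ are non-negative. This gives the required factorization of $\rho(b)$ over $\C$. It is unique, hence real.
\end{proof}

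Normalize this representation and fix $k\in L^*$ and $X\in\mathfrak l$. Set $A_\epsilon=k\exp(\epsilon X)$. The next deformation is a shear along a leaf spiralling to the curve from both sides, in the spirit of Thurston's cataclysms (compare \cite{Dre}).

\begin{lem}\label{shear}
There is a smooth path of normalized positive representations $\rho_\epsilon$, for $\epsilon\in(0,1]$, with $\rho_1=\rho$ and $\rho_\epsilon(a)=A_\epsilon$.
\end{lem}
\begin{proof}
Write $A=\rho(a)$ and $B=\rho(b)=n^-mn^+$ as in Lemma \ref{generic}. Let $X'=\Ad(n^-)X$, so that $\Ad(B^{-1})X'=\Ad(n^+)^{-1}X$. With $z=\exp((\epsilon-1)X')$, we get
\[Az\in A_\epsilon N_X^-,\qquad AB^{-1}zB\in A_\epsilon N_X^+ .\]
Since $\Ad(A_\epsilon)$ has no eigenvalue of modulus $1$ on the Lie algebra of $N_X^\pm$, the map $\nu\mapsto\nu A_\epsilon\nu^{-1}$ is a diffeomorphism $N_X^\pm\to A_\epsilon N_X^\pm$. So there are unique $\nu_\pm\in N^\pm_X$, smooth in $\epsilon$, with
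\[Az=\nu_-A_\epsilon\nu_-^{-1},\qquad AB^{-1}zB=\nu_+A_\epsilon\nu_+^{-1}.\]
Put $A'=Az$ and $B'=B\nu_+\nu_-^{-1}$. Then $B'A'B'^{-1}=BAB^{-1}z$, and hence $[A',B']=[A,B]$. Replacing $(A,B)$ by $(A',B')$ and keeping the other generators therefore defines a representation of $\Gamma$. Let $\rho_\epsilon$ be its conjugate by $\nu_-^{-1}$. It is positive because positive representations fill whole components, and it is normalized by continuity.
\end{proof}

\subsection{The limit of the limit curves}
As $\epsilon\to0$ the limit curves may leave every compact subset of $D^\pm/\exp(\R X)$. We show that a twist prevents this. Let $Z^\circ$ be the identity component of the centralizer of $k$ and $X$ in $L$.

\begin{lem}\label{limit}
Let $\epsilon_n\to0$, and let $x_n\in D^+$ satisfy $x_n<A_{\epsilon_n}\cdot x_n$. After passing to a subsequence, there are $z_n\in Z^\circ$ such that $z_n\cdot x_n$ converges to a point of $D^+$ fixed by $k$.
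\end{lem}
\begin{proof}
\textbf{Step 1 -- Convergence.} By (P2), $\pi(x_n)=\Ad(l_n)e_+$ with $l_n\in L^\circ$. Consider the elements $g=l_n^{-1}A_{\epsilon_n}^jl_n$ with $0\leq j\leq2/\epsilon_n$. For the order defined by $c$, the vector $\Ad(g^{-1})e_+$ lies in the interval $[0,e_+]$. The determinant of $g$ on $\g_1$ is bounded, so the volume of $[0,\Ad(g^{-1})e_+]=\Ad(g^{-1})[0,e_+]$ is bounded below. Hence $\Ad(g^{-1})e_+$ stays in a compact subset of $\mathring c$, and the elements $g$ are uniformly bounded.

Take $j=\lceil1/\epsilon_n\rceil$. On distinct eigenspaces of $\ad(\Ad(l_n^{-1})X)$, the eigenvalues of $\Ad g$ then have uniformly separated moduli. So the projections to these eigenspaces are bounded, and $\Ad(l_n^{-1})X$ is bounded. Taking $j=1$ shows that $l_n^{-1}kl_n$ is bounded too. Semisimple conjugacy classes in a real reductive group are closed. Applying this to $X$ in $L$, and then to $k$ in $Z_L(X)$, we find $z_n\in Z^\circ$ with $z_nl_n$ bounded.

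Replace $x_n$ by $z_n\cdot x_n$. By (P1), a subsequence converges to some $x\in U^{\geq0}$ with $v=\pi(x)\in\mathring c$. In the limit $x\leq k\cdot x$, so $\Ad(k)v-v\in c$. Since $k$ is elliptic this forces $\Ad(k)v=v$, and then $k\cdot x=x$ by (P1). Passing to the limit in $x_n<A_{\epsilon_n}^j\cdot x_n$ with $j\epsilon_n\to t$ gives $x\leq\exp(tX)\cdot x$ for all $t\geq0$. By (P1) the tangent cone of $U^{\geq0}$ at the identity is $c$, so differentiating at $t=0$ gives
\[\Ad(x^{-1})X=X+\zeta,\qquad\zeta=[X,v]\in c .\]

\textbf{Step 2 -- Transversality.} It remains to see that $x$ is transverse to $0$. Let $y=\lim_{t\to\infty}\exp(tX)\cdot x$. The flags transverse to $0$ form an invariant neighborhood of $\infty$, so it suffices to show that $y=\infty$.

The hyperbolic element $X$ fixes $y$, and hence also fixes a flag transverse to $y$. Choose $g\in G$ sending $0$ to $y$ and $\infty$ to that flag, so that $X'=\Ad(g^{-1})X$ lies in $\mathfrak l$. The flag $g^{-1}\cdot x$ flows to $0$ under $X'$, so it is transverse to $\infty$. After multiplying $g$ on the right by an element of $L$, we have $g^{-1}x=x'n$ in $G$, with $x'\in U$ and $n\in U^-$. Then
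\[\Ad(x'^{-1})X'=\Ad(n)(X+\zeta).\]
Let $\Upsilon$ be the component of $\log n$ in $\g_{-1}$. Comparing degrees $0$ and $1$ gives
\[X'=X+[\Upsilon,\zeta],\qquad[X',\pi(x')]=\zeta .\]

The vectors of $c$ which tend to $0$ under $\exp(t\ad X')$ as $t\to\infty$ form a face of $c$. Its span $\mathfrak f$ is invariant under $\ad X'$. Since $\pi(x')$ tends to $0$ under this flow, so does $\zeta$, and $\zeta\in\mathfrak f$. By Lemma \ref{face}, $\mathfrak f$ is invariant under $\ad X=\ad X'-\ad[\Upsilon,\zeta]$. As $\ad X$ is invertible on $\g_1$, we get $v\in\mathfrak f$. But $v\in\mathring c$, so $\mathfrak f=\g_1$. Thus $X'$ contracts all of $\mathfrak u$, and $y$ is an attracting fixed point of $\exp X$. Hence $y=\infty$.
\end{proof}

\subsection{An embedded wall}
\begin{proof}[Proof of Proposition \ref{collar}]
Choose $t^-\in J^-\cap\partial\Gamma_1$ and $t^+\in J^+\cap b^{-1}\partial\Gamma_1$. For $z^\pm\in Z^\circ$ we can deform $\rho_\epsilon$ by conjugating its restriction to $\Gamma_1$ by $z^-$ and replacing $\rho_\epsilon(b)$ by $z^-\rho_\epsilon(b)(z^+)^{-1}$. This does not change the image of $a$, and it moves the value of the limit map at $t^\pm$ by $z^\pm$. Apply Lemma \ref{limit} at $t^+$, and at $t^-$ with the cone $-c$. We obtain deformations $\rho_n$ with limit maps $\xi_n$ such that
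\[\rho_n(a)=A_{\epsilon_n},\qquad\epsilon_n\to0,\qquad\xi_n(t^\pm)\to x^\pm\in D^\pm,\qquad k\cdot x^\pm=x^\pm .\]
Let $\Delta_n^\pm$ be the diamond, for $\xi_n$, of the subarc of $J^\pm$ between $t^\pm$ and $a^2t^\pm$. It is an order interval whose two ends tend to $x^\pm$, so it shrinks to $x^\pm$.

Let $R=\overline{\langle k\rangle}\exp(\R X)$. Take a positive field $Z_0$ for $R$ and, by Proposition \ref{wall}, a wall with $\Phi(R\cdot x^\pm)\subset\Int V^\pm$. It is a wall for each $\langle A_{\epsilon_n}\rangle$. We claim that $\rho=\rho_n$ works for large $n$. Property (i) holds because $\xi_n(J^\pm)\subset R\cdot\Delta_n^\pm$.

Suppose that (ii) fails for infinitely many $n$. Along a subsequence there are fixed signs $\delta,\delta'$, elements $\gamma_n\in\Gamma$, and points $\omega_n\in V^\delta$ and $\omega_n'\in V^{\delta'}$ with
\[\gamma_nH^\delta\cap H^{\delta'}=\varnothing,\qquad\rho_n(\gamma_n)\omega_n=\omega'_n .\]
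The subgroups $\langle A_{\epsilon_n}\rangle$ are uniformly cocompact in $R$. So, multiplying $\gamma_n$ on both sides by powers of $a$, we may assume that $\omega_n\to\omega\in V^\delta$ and $\omega_n'\to\omega'\in V^{\delta'}$.

The arc $\gamma_nJ^\delta$ lies in $J^{-\delta'}$. Our curve is simple, so $\gamma_n\ell$ does not cross $a\gamma_n\ell$, and the arc is disjoint from its translate by $a$. Its diamond $\rho_n(\gamma_n)D^\delta$ is therefore contained in $A_{\epsilon_n}^{j_n}\Delta_n^{-\delta'}$ for some $j_n\in\Z$. Whether or not $j_n\epsilon_n$ is bounded, a subsequence of these sets shrinks to a point
\[y^+\in R\cdot x^{-\delta'}\cup\{0,\infty\}.\]
By (C) we may assume that $\rho_n(\gamma_n)$ is contracting with attracting pole $y^+$. The same argument for $\gamma_n^{-1}$ puts the repelling pole $y^-$ in $R\cdot x^{-\delta}\cup\{0,\infty\}$. By the choice of the wall, $\omega\notin\Phi_{y^-}$ and $\omega'\notin\Phi_{y^+}$. This contradicts (T2).
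\end{proof}

The wall now cuts the quotient manifold as in Maskit's combination theorem. Let $N_0=\rho(\Gamma_1)\backslash\Omega_{\rho|\Gamma_1}$, a closed manifold.

\begin{prop}\label{cut}
For $\rho$ as in Proposition \ref{collar}, the sets $V^+/\langle a\rangle$ and $\rho(b)V^-/\langle bab^{-1}\rangle$ embed disjointly in $N_0$. The manifold $\W_\rho$ is obtained by removing their interiors and identifying their boundaries by $\rho(b)$.
\end{prop}
\begin{proof}
By (i), $V(H)\subset\Omega_{\rho|\Gamma_1}$ for each half-plane $H$ complementary to $\tilde S_1$. By (ii) these sets are pairwise disjoint. This proves the first statement. Let $\mathcal E$ be the complement of their interiors in $\Omega_{\rho|\Gamma_1}$. By (i), $\mathcal E\subset\Omega_\rho$. By (ii), two distinct $\Gamma$--translates of $\mathcal E$ are disjoint unless the corresponding translates of $\tilde S_1$ are adjacent, and in that case they meet in the common translate of $Y$.

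It remains to see that these translates cover $\Omega_\rho$. If $\omega\in\Omega_\rho$ lies in none, then there is an infinite strictly decreasing sequence of half-planes $H_n=\gamma_nH^\delta$ with $\omega\in V(H_n)$. Multiplying $\gamma_n$ on the right by powers of $a$ and passing to a subsequence, we get $\rho(\gamma_n)^{-1}\omega\to\omega'\in V^\delta$ and $\gamma_n^{\pm1}\to\tau^\pm\in\partial\Gamma$. The elements $\gamma_n^{-1}$ send a point outside $H_1$ into $H^{-\delta}$, so $\tau^-\in\overline{J^{-\delta}}$. Then $\omega'\notin\Phi_{\xi(\tau^-)}$ by (i), and $\omega\notin\Phi_{\xi(\tau^+)}$. This contradicts (T2).
\end{proof}

\section{Topology of the quotient for positive representations}\label{sec:top}
\subsection{Deforming the cut-open representation}
Let $\rho$ be any normalized positive representation, with limit map $\xi$. The following lemma uses generalized Schottky groups, as in the work of Burelle and Treib \cite{BT}.

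\begin{lem}\label{schottky}
There is a smooth path $\sigma_r$, for $r\in[0,1]$, of Anosov representations of $\Gamma_1$ with positive limit maps, such that $\sigma_0=\rho|\Gamma_1$ and $\sigma_1(\gamma)=\iota\phi(\gamma)\chi(\gamma)$ for a homomorphism $\chi:\Gamma_1\to C$.
\end{lem}
\begin{proof}
The group $\phi(\Gamma_1)$ is a Fuchsian Schottky group. So there are open arcs $J_\gamma$ with disjoint closures, indexed by free generators and their inverses, such that $\gamma$ maps the arc $J_{\gamma^{-1}}^*$ complementary to $J_{\gamma^{-1}}$ onto $J_\gamma$. Let $E$ be the set of their endpoints. Consider the pairs $(\eta,\sigma)$ where $\eta:E\to\F_\Theta$ is positive, $\sigma\in\Hom(\Gamma_1,G)$, and $\sigma(\gamma)$ carries frames of $J^*_{\gamma^{-1}}$ to frames of $J_\gamma$ for each generator $\gamma$. One such pair is $(\xi|E,\rho|\Gamma_1)$.

These pairs form a smooth bundle over the connected space of positive maps $\eta$, whose fiber is a power of $L^*$. So we can deform to a pair with $\eta=\xi_\iota|E$. There $\sigma(\gamma)=\iota\phi(\gamma)\beta l\beta^{-1}$, with $\beta$ a frame in the image of $\iota$ and $l\in L^*$. Since $L^*/C$ is connected, we can move each $l$ into $C$. This gives $\sigma_1$.

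We check that $\sigma$ is Anosov with positive limit map, for every pair. Extend $\eta$ equivariantly to $\Gamma_1E$, adding one translate of $E$ at a time. At each step the old and the new points lie on the two sides of an arc for which they have a common frame, so the extension remains positive. For a reduced word $\gamma_1\gamma_2\cdots$, the arcs $\gamma_1\cdots\gamma_{n-1}J_{\gamma_n}$ are strictly nested. If $\beta_\gamma$ is a frame of $J_\gamma$, their successive frames differ by elements $\beta_\gamma^{-1}\sigma(\gamma)\beta_{\gamma'}$ of a finite subset of $\Sigma$. By Lemma \ref{semigroup}(ii), their diamonds shrink uniformly to points. This defines a continuous equivariant map on $\partial\Gamma_1$. It is positive, since distinct points lie in disjoint arcs. Finally, $\sigma(\gamma_1\cdots\gamma_n)$ maps the diamond of $J^*_{\gamma_n^{-1}}$ onto the $n$--th of these diamonds, so (C) gives the required contraction.
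\end{proof}

Choose smooth paths of frames $\beta_1(r)$ of $J^+$ and $\beta_2(r)$ of $bJ^+$, for the limit map of $\sigma_r$, with $\beta_1(0)=1$ and $\beta_2(0)=\rho(b)$. As $L^*/C$ is connected, we can arrange that
\[\beta_1(1)=\kappa_1,\qquad\beta_2(1)=\iota\phi(b)\kappa_2,\qquad\kappa_1,\kappa_2\in C.\]
On three sides of the square $Q=[0,1]\times[1,2]$, define a map $A$ to $\mathcal L$ by
\[A(0,s)=\rho(a),\qquad A(r,1)=\beta_1^{-1}\sigma_r(a)\beta_1,\qquad A(r,2)=\beta_2^{-1}\sigma_r(bab^{-1})\beta_2 .\]
The two ends of this path lie in the coset $\iota\phi(a)C$. Since $L^*/C$ is contractible, $A$ extends to a smooth map $Q\to L^*$ with
\[A(1,s)=\iota\phi(a)\kappa(s),\qquad\kappa(s)\in C .\]
Multiply $A$ by $\exp(\mu h)$, where $\mu\geq0$ vanishes on $\partial Q$ and is large away from it. Then $A(Q)\subset\mathcal L$.

These choices define the bundle of Theorem A. Regard $S$ as the union of $S_1$ and the annulus $(\ell/\langle a\rangle)\times[1,2]$. Let $\mathcal P$ be the principal $C$--bundle which is flat over $S_1$ with holonomy $\chi$, has monodromy $\kappa(s)$ over the circle $(\ell/\langle a\rangle)\times\{s\}$, and is glued at $s=1,2$ by $\kappa_1,\kappa_2$. No flag variety or ideal enters this definition.

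\subsection{Deforming the quotient manifold}
\begin{thm}\label{main}
Let $\rho:\Gamma\to G$ be positive and let $\mathcal P$ be as above. For every compatible extension, every flag variety $\F$ and every balanced ideal, $\W_\rho$ is diffeomorphic to $(\mathcal P_\phi\times_S\mathcal P)\times_{\SO(2)\times C}M$. The diffeomorphism identifies the $\Gamma$--covering $\Omega_\rho$ with the pullback of $\tilde S$.
\end{thm}
\begin{proof}
By (T3) we may replace $\rho$ by the deformation given by Proposition \ref{collar}. We can keep the same $\mathcal P$. Indeed, precede the path $\sigma_r$ by the reverse of this deformation, along which we take $\beta_1=1$, take for $\beta_2$ the image of $b$, and take for $A(r,s)$ the image of $a$.

\medskip\noindent\textbf{Step 1 -- A field over the square.}
Let $\Z$ act on $\mathcal O=Q\times\Omega_*$ through $A$. In \eqref{average} take $Z'=(1-r)Z_0+r(e_++e_-)$, and take $\vartheta$ with $\sum_j\vartheta\circ\rho(a)^j=1$ and with large enough support. The resulting positive field equals $Z_0$ over the side $r=0$. Over the side $r=1$ it has the form of Example \ref{modelwall}. Let $K^\pm$ and $\mathcal Y\to Q$ be as in Section \ref{sec:walls}.

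\medskip\noindent\textbf{Step 2 -- A family of closed manifolds.}
By (T3), the manifolds $N_r=\sigma_r(\Gamma_1)\backslash\Omega_{\sigma_r}$ form a bundle over $[0,1]$. Call a pair of walls $V_1^\pm$ over $(r,1)$ and $V^\pm_2$ over $(r,2)$ \emph{admissible} if $\beta_1(r)$ and $\beta_2(r)$ induce an embedding
\[V_1^+/\Z\ \sqcup\ V_2^-/\Z\longrightarrow N_r .\]
Given such a pair, remove the interior of the image. The boundary of what is left is identified with $\mathcal Y_{(r,1)}\sqcup\mathcal Y_{(r,2)}$. Attach the neck $\mathcal Y|_{\{r\}\times[1,2]}$ along this boundary, and call the result $\W_r$.

The region between two disjoint nested walls is a product foliated by flow lines. So shrinking $V_1^+$ and $V_2^-$ only lengthens the neck. Any two admissible pairs contain a common smaller one, and hence $\W_r$ does not depend on the pair, up to diffeomorphism.

Admissible pairs exist smoothly in $r$. Indeed, $\beta_1D^+$ and $\beta_2D^-$ are the diamonds of $J^+$ and $bJ^-$. These two arcs represent the two $\Gamma_1$--orbits of components of $\mathbb{RP}^1\setminus\partial\Gamma_1$, and their stabilizers are $\langle a\rangle$ and $\langle bab^{-1}\rangle$. By (T1), the thickenings of the diamonds of all these components are pairwise disjoint and lie in $\Omega_{\sigma_r}$. Therefore $\beta_1$ and $\beta_2$ define an injective map from the compact set
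\[(K^+|_{s=1})/\Z\ \sqcup\ (K^-|_{s=2})/\Z\]
to $\bigcup_rN_r$, which is a local diffeomorphism near this set. So it is an embedding on a neighborhood. If $V^\pm$ is any wall over $Q$ and $t$ is large, then $\psi^t(V^\pm)|_{s=1}$ and $\psi^{-t}(V^\pm)|_{s=2}$ are admissible for every $r$.

With this choice the $\W_r$ are the fibers of a proper submersion to $[0,1]$. By Ehresmann's theorem, $\W_0\cong\W_1$.

\medskip\noindent\textbf{Step 3 -- The two ends.}
For $r=0$, use the wall of Proposition \ref{collar} at both $s=1$ and $s=2$. The neck is the product $(Y/\Z)\times[1,2]$. By Proposition \ref{cut}, the pair is admissible and $\W_0\cong\W_\rho$.

For $r=1$, use the wall of Example \ref{modelwall}. It is admissible because $\bar p$ is equivariant and $C$--invariant. Then $\W_1$ is the union of
\[\sigma_1(\Gamma_1)\backslash p^{-1}(\tilde S_1)\qquad\text{and}\qquad\bigcup_{s\in[1,2]}\langle\iota\phi(a)\kappa(s)\rangle\backslash p^{-1}(\ell),\]
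glued by $\kappa_1$ and $\iota\phi(b)\kappa_2$. All identifications are made by elements of $\SL(2,\R)\times C$. Their first components define $\mathcal P_\phi$ and their second components define $\mathcal P$. By \eqref{model}, $\W_1$ is the stated associated bundle.

Finally, each $\W_r$ has a $\Gamma$--covering, induced from the $\Gamma_1$--covering of $N_r$ and the $\langle a\rangle$--covering of the neck, and glued by $1$ and $b$. It varies continuously with $r$. It is $\Omega_\rho$ for $r=0$ and the pullback of $\tilde S$ for $r=1$.
\end{proof}

Theorem A follows from Theorem \ref{main} and Example \ref{ext}.

\section{Simply-connected domains}\label{sec:sc}
We use three classical results, in addition to the $h$--cobordism theorem.
\begin{itemize}
\item Cappell \cite[Theorem 1 and its relative form]{Cap}: consider a simple homotopy equivalence from a compact manifold of dimension at least $6$ to a Poincar\'e pair, and a two-sided codimension one Poincar\'e subpair whose fundamental group injects as a square-root closed subgroup. If the map is split on the boundary, it is homotopic relative to the boundary to a split map. Split means that the map is transverse to the subpair and is a homotopy equivalence over it and over its complement.
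\item Browder--Levine \cite{BL}: if $Y$ is a closed manifold of dimension at least $6$ with finitely generated homotopy groups, then a map $Y\to S^1$ inducing an isomorphism on $\pi_1$ is homotopic to a smooth fibration.
\item Cerf \cite{Cerf}: if $M$ is closed and simply-connected of dimension at least $5$, the space of submersions $M\times[0,1]\to[0,1]$ which are standard near the boundary is connected.
\end{itemize}

\begin{proof}[Proof of Theorem B]
Write $\Omega=\F\setminus K$ and $d=\dim_\R\F$. The set $K$ is a fiber bundle over $\partial\Gamma$ whose fiber is a finite union of Schubert varieties. By Alexander--Lefschetz duality, $H_*(\Omega)$ is finitely generated. Being simply-connected, $\Omega$ is homotopy equivalent to a finite complex.

Let $f:\W\to S$ classify the covering $\Omega\to\W$, and replace it by a homotopy equivalent fibration $E\to S$. The fiber has the homotopy type of $\Omega$. By \cite{Gtl} it is a Poincar\'e complex of dimension $d-2$, and the restriction of $E$ to a compact submanifold of $S$ is a Poincar\'e pair. The Whitehead groups of $\Gamma$ and of free groups vanish \cite{Wal}, so all homotopy equivalences below are simple.

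The subgroup of $\Gamma$ generated by a non-separating simple closed curve is square-root closed. Split $\W\to E$ over this curve. By the Browder--Levine theorem, we may assume that $f$ is a smooth fibration over the curve. Now cut the remaining surface into a disc along disjoint arcs. The trivial subgroup of a free group is square-root closed, so we can split over these arcs one at a time, relative to the boundary. The preimage of each arc is a simply-connected $h$--cobordism of dimension $d-1\geq6$, hence a product. So we may assume that $f$ is a fibration over the arcs as well.

We are left with a manifold $W$ over a square, whose boundary fibers over the boundary of the square. The inclusion of a fiber $M$ in $W$ is a homotopy equivalence. Trivialize the fibration over three sides. The relative $h$--cobordism theorem extends this to a diffeomorphism $W\cong M\times[0,1]^2$. Over the fourth side we then have two submersions $M\times[0,1]\to[0,1]$, namely $f$ and the projection. By Cerf's theorem they are joined by a path of submersions. Inserting this path in a collar gives a fibration $W\to[0,1]^2$ which agrees with $f$ on the boundary. Regluing gives a fibration $\W\to S$.
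\end{proof}

\begin{proof}[Proof of Corollary C]
In each case $\F$ is simply-connected and $\dim_\R\F\geq10$. We show that $K$ is locally contained in finitely many locally flat topological submanifolds of codimension $n\geq3$. Paths and discs can then be pushed off $K$ by general position, one chart at a time, and Theorem B applies.

(i) The set $K$ consists of the flags which share their line or their hyperplane with some $\xi(t)$. The flags with a real line form a submanifold of codimension $n$, and so do the flags with a real hyperplane.

(ii) Here $K$ is the union of the projective spaces of the complexifications of the $n$--planes $\xi(t)$. Near a point of $K$, choose real linear coordinates $(z,z')\in\C^n\times\C^n$ and the affine chart $z_1=1$, so that $K$ is given by $z'=T_tz$ for real matrices $T_t$. By transversality, the equation $\operatorname{Re}z'=T_t\operatorname{Re}z$ determines $t$ continuously. By Tietze's theorem, $T_t=T(\operatorname{Re}z,\operatorname{Re}z')$ for a continuous matrix-valued function $T$. So $K$ lies locally in
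\[\{\operatorname{Im}z'=T(\operatorname{Re}z,\operatorname{Re}z')\operatorname{Im}z\}.\]
This is the graph of a continuous map to $\R^n$, and so it is flat. The argument is known as Klee's trick.

(iii) Here $K$ consists of the Lagrangians containing one of the lines $\xi(t)$. Near a point of $K$, choose real symplectic coordinates in which Lagrangians are graphs of complex symmetric matrices $T$, and $\xi(t)$ is spanned by a real vector $(u_t,v_t)$ whose first entry is $1$. Then $K$ is given by $(\operatorname{Re}T)u_t=v_t$ and $(\operatorname{Im}T)u_t=0$. The first equation determines $t$ continuously. The second then expresses the first column of $\operatorname{Im}T$ as a continuous function of the other coordinates, and we conclude as in (ii).
\end{proof}

\end{document}
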